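\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{\sc Entropy and length rigidity in finite volume without pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Peign\'e and Sambusetti proved that a finite volume $n$-manifold with $-b^2\le K\le-1$ has entropy at least $n-1$, with equality only in constant curvature. Assuming only $K\le0$, we bound the critical exponent from below by a curvature integral, with equality exactly for the locally symmetric manifolds, of any rank. If $K\le-1$, the sharp bound is $n-1$ in general, $n$ for K\"ahler metrics and $n+2$ for quaternionic K\"ahler metrics, and it characterizes the corresponding hyperbolic space. We also prove that a negatively curved, locally symmetric manifold of finite volume is determined by its marked length spectrum among all finite volume manifolds with $K<0$, as those authors expected.
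\end{abstract}

\section{Introduction}

The problem of recognizing a locally symmetric metric from its entropy or from the lengths of its closed geodesics has mostly been studied on compact manifolds. For a manifold $\bar X=\Gamma\backslash X$ of finite volume, one must first distinguish the volume entropy $Ent(X)$ of the universal covering from the {\em critical exponent}
$$\delta_\Gamma=\limsup_{R\to\infty}\frac1R\log\#\{\gamma\in\Gamma\mid d(o,\gamma o)\le R\}.$$
One has $\delta_\Gamma\le Ent(X)$, sometimes strictly \cite{DPPS}. In negative curvature $\delta_\Gamma$, when finite, is the topological entropy of the geodesic flow (see \cite{OP}, and \cite{LL} without pinching). Peign\'e and Sambusetti \cite{PS} proved by the barycenter method that if $-b^2\le K\le-1$, then $\delta_\Gamma\ge n-1$, with equality if and only if $\bar X$ is hyperbolic. Their proof uses both curvature bounds, and they point out that the statement does not carry over as it is to the other symmetric spaces.

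Our main result needs neither bound, and it detects all symmetric spaces of nonpositive curvature. If $K\le0$ and $v$ is a unit vector, set
$$Q(v)=-R(\cdot,v)v|_{v^\perp},\qquad \kappa(v)=\tr\sqrt{Q(v)}.$$
Fix a base point in $\bar X$, and let $G$ be the closure of the holonomy group at that point. Each unit vector $e$ there defines a probability measure $\lambda_e$ on the unit tangent bundle $U\bar X$:
$$\int f\,d\lambda_e=\frac1{\vol(\bar X)}\int_{\bar X}\int_Gf(\tau_xge)\,dg\,dx,$$
where $\tau_x$ is any parallel transport from the base point to $x$. The mean of the $\lambda_e$ is the Liouville probability measure $\lambda$. If $G$ is transitive on the unit sphere, for instance if $K<0$, then $\lambda_e=\lambda$ for all $e$.

\begin{theorem}\label{main}
Let $\bar X$ be a complete manifold of finite volume with $K\le0$. Then
\begin{equation}\label{eqmain}
\delta_\Gamma\ \ge\ \sup_e\int\kappa\,d\lambda_e\ \ge\ \int\kappa\,d\lambda .
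\end{equation}
Suppose $\delta_\Gamma<\infty$. The first inequality is an equality if and only if $\bar X$ is locally symmetric. Both are equalities if and only if $\bar X$ is flat, or locally symmetric of negative curvature.
\end{theorem}

No integrability is required of the curvature, and $\Gamma$ need not be finitely generated. The function $\kappa$ was introduced by Osserman and Sarnak \cite{OS}. On {\em compact} manifolds, they (for $K<0$) and Ballmann and Wojtkowski \cite{BW} (for $K\le0$) proved that the entropy of $\lambda$ is at least $\int\kappa\,d\lambda$, with equality only for locally symmetric metrics; see also \cite{KK}. We use their computation with the Riccati equation. Their argument also rests on Pesin's formula, which Riquelme \cite{Ri} extended to finite volume for pinched curvature with bounded derivatives. We avoid that formula by comparing the Jacobian of the exponential map directly with the Poincar\'e series. Neither ergodicity nor any description of the ends is needed.

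Suppose now $K\le-1$. Then $X$ is irreducible and not Ricci flat. By Berger's classification \cite[Ch.~10]{Bes}, its holonomy is that of an $n$-dimensional hyperbolic space $X_0$, which we scale to have maximal curvature $-1$. The entropy $h_0$ of $X_0$ is as follows.
\begin{center}
\begin{tabular}{c|cccc}
holonomy&$SO(n)$&$U(\frac n2)$, $n\ge4$&$Sp(\frac n4)Sp(1)$, $n\ge8$&$Spin(9)$\\ \hline
$X_0$&real&complex&quaternionic&Cayley\\
$h_0$&$n-1$&$n$&$n+2$&$22$
\end{tabular}
\end{center}

\begin{theorem}\label{holo}
Let $\bar X$ be a complete $n$-manifold of finite volume with $K\le-1$, and let $X_0$ be as above. The function $\sigma=\scal_{X_0}-\scal_{\bar X}$ is nonnegative, and
$$\delta_\Gamma\ \ge\ h_0+\frac{c_n}{\vol(\bar X)}\int_{\bar X}\big(\sqrt{1+\sigma}-1\big),$$
where $c_n>0$ depends only on $n$. Moreover, $\delta_\Gamma=h_0$ if and only if $X$ is isometric to $X_0$.
\end{theorem}

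This contains the entropy theorem of \cite{PS}. As in that theorem, and unlike those of Hamenst\"adt \cite{Ha1} and Besson--Courtois--Gallot \cite{BCG}, no locally symmetric manifold homotopy equivalent to $\bar X$ is given in advance.

When such a manifold is given, \cite[Theorem 1.1]{PS} shows that equality of the marked length spectra forces an isometry, again for $-b^2\le K\le-1$ and with the symmetric metric normalized between $-4$ and $-1$. The authors expect the curvature bounds to be unnecessary, and we confirm this. Write $\ell(\gamma)=\inf_xd(x,\gamma x)$.

\begin{theorem}\label{mls}
Let $\bar X$ and $\bar X_0$ be complete manifolds of finite volume with $K<0$, the second one locally symmetric. Every isomorphism $\pi_1(\bar X)\to\pi_1(\bar X_0)$ which preserves $\ell$ is induced by an isometry.
\end{theorem}

Here the curvature of $\bar X$ may approach both $0$ and $-\infty$. The compact case follows from \cite{Ha2} and \cite{BCG}, or from \cite{Ka} for surfaces; for surfaces with cusps see also \cite{Cao}. Two obstacles to using Storm's finite volume version \cite{St} of \cite{BCG} are singled out in \cite{PS}: the length spectrum is not known to control the volume, nor the volume entropy. We remove both by a local comparison of the Liouville measures. The idea of reading these measures from cross-ratios is Hamenst\"adt's \cite{Ha2}.

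We do not prove the finite volume analogue of Katok's conjecture, according to which $\lambda$ has maximal entropy only for locally symmetric metrics. For closed negatively curved manifolds of dimension at least $3$, a proof is given in the recent preprint \cite{OAI}, which we do not use.

\medskip
{\small {\sc Notations.} Manifolds are smooth, connected and of dimension $n\ge2$. The geodesic flow is $g_t$, the footpoint map is $\pi$, and $\|\cdot\|$ is the operator norm.}

\section{Geometry at infinity in nonpositive curvature}

Let $X$ be complete and simply connected, with $K\le0$. For $\xi\in X(\infty)$, put $b_\xi(x,y)=\lim_{z\to\xi}\big(d(x,z)-d(y,z)\big)$.

\subsection{On spheres and horospheres}\label{horo}

For $v\in UX$, let $A_r(v)>0$ be the shape operator, at $\pi v$, of the sphere of radius $r$ centered at $\pi g_{-r}v$. Let $j(v,t)$ be the volume density in polar coordinates at $\pi v$. The operator $M(t)=A_t(g_tv)$ satisfies
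\begin{equation}\label{ric}
M'+M^2=Q,\qquad(\log j)'=\tr\,M .
\end{equation}
Given a unit vector $w\perp v$, we have $A_rw=Y_r'(0)$, where $Y_r$ is the Jacobi field with $Y_r(0)=w$ and $Y_r(-r)=0$. Norms of Jacobi fields are convex. Hence, for $s>r$, the field $Y_s-Y_r$, which vanishes at $0$, has norm at most $1$ at $-r$, and its derivative at $0$ has norm at most $1/r$. So $A_r$ converges to an operator $A\ge0$, and
\begin{equation}\label{unif}
\|A_r-A\|\le1/r .
\end{equation}
In particular $A$ is continuous on $UX$, is invariant under isometries, and solves $A'+A^2=Q$ along geodesics. The function $b_\xi(\cdot,y)$ is $C^2$. If $v$ is its gradient at some point, its Hessian there is $A(v)$ on $v^\perp$ and has $v$ in its kernel (cp.~\cite{HI}). Thus its gradient and Hessian are jointly continuous in the point and in $\xi$.

If $K<0$, then $A>0$. Indeed, if $A(v)w=0$ with $w\ne0$, extend $w$ by parallel transport: the nonnegative function $\langle Aw,w\rangle$ would vanish with derivative $\langle Qw,w\rangle>0$.

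\subsection{Lattices in negative curvature}\label{latt}

Assume here that $K<0$ and that $\Gamma\backslash X$ has finite volume. No geodesic bounds a flat strip, and every vector is nonwandering. The following facts are then classical \cite{Ba1}, \cite[III.1--3]{Ba2}.

\smallskip
\noindent(a) If $\xi,\eta\in X(\infty)$ are joined by a geodesic, this geodesic is unique. Nearby pairs in $X\cup X(\infty)$ are joined as well, and their geodesics converge to it as the pair tends to $(\xi,\eta)$.

\noindent(b) For such $\xi,\eta$ there are $\gamma_i\in\Gamma$ with $\gamma_io\to\xi$ and $\gamma_i^{-1}o\to\eta$. For any such sequence, $\gamma_i$ has an axis for large $i$, whose endpoints converge to $\xi$ and $\eta$.

\noindent(c) The limit set of $\Gamma$ is $X(\infty)$, and every orbit in $X(\infty)$ is dense.

\smallskip
By (a), the Gromov product extends continuously to such pairs, by the formula $2(\xi|\eta)_x=b_\xi(x,y)+b_\eta(x,y)$ with $y\in\,]\eta,\xi[$. In the situation of (b),
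\begin{equation}\label{closing}
d(o,\gamma_io)-\ell(\gamma_i)\longrightarrow2(\xi|\eta)_o .
\end{equation}
To see this, take $y_i\to y$ on the axes and write the left side as
$$[d(o,\gamma_iy_i)-d(y_i,\gamma_iy_i)]+[d(o,\gamma_i^{-1}o)-d(y_i,\gamma_i^{-1}o)].$$

\section{Entropy rigidity}

We prove Theorems \ref{main} and \ref{holo} here, and we may assume $\delta_\Gamma<\infty$. Put $S=\sqrt Q$ and consider the continuous function
$$\mathcal E=\frac{\|A-S\|^2}{4(1+\|A\|)}$$
on $U\bar X$. Both theorems rest on the following estimate.

\begin{proposition}\label{key}
For every bounded, measurable, flow invariant function $\psi\ge0$ on $U\bar X$,
$$\int\psi\,(\kappa+\mathcal E)\,d\lambda\le\delta_\Gamma\int\psi\,d\lambda .$$
\end{proposition}

We first draw the consequences, and prove the proposition in \S\ref{proofkey}.

\subsection{Proofs of Theorems \ref{main} and \ref{holo}}

{\bf The inequality.} For a continuous $f\ge0$ write $\bar f(e)=\int f\,d\lambda_e$. This function of $e$ is $G$-invariant, and lower semicontinuous by Fatou's lemma. A continuous $G$-invariant function $\psi\ge0$ on the unit sphere extends by parallel transport to a flow invariant function on $U\bar X$. Proposition \ref{key} then reads
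$$\int\psi(e)\,(\bar\kappa+\bar{\mathcal E})(e)\,de\le\delta_\Gamma\int\psi(e)\,de .$$
By averaging over $G$, the same holds for every continuous $\psi\ge0$. So the open set $\{\bar\kappa+\bar{\mathcal E}>\delta_\Gamma\}$ is empty:
\begin{equation}\label{all}
\bar\kappa(e)+\bar{\mathcal E}(e)\le\delta_\Gamma\qquad\mbox{for all }e .
\end{equation}
This proves (\ref{eqmain}).

\medskip\noindent
{\bf The equality case.} For any unit vector $v$ and orthonormal basis $(e_i)$ at $x$,
$$\kappa(v)\le\sqrt{(n-1)|\scal(x)|}\le\sqrt{n-1}\,\sum_i\kappa(e_i).$$
Averaging over bases shows that $x\mapsto\max_{U_x\bar X}\kappa$ is integrable. Hence $\bar\kappa$ is continuous, and it attains its maximum at some $e$.

Suppose that $\bar\kappa(e)=\delta_\Gamma$. By (\ref{all}), $\mathcal E$ vanishes on the support of $\lambda_e$. This support contains $e$ and is invariant under parallel transport, hence under the flow. Along its geodesics $A^2=Q$, so $A'=0$ and $Q'=0$. In other words,
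\begin{equation}\label{par}
(\nabla_vR)(\cdot,v)v=0\qquad\mbox{for every parallel translate $v$ of $e$.}
\end{equation}
Write the de Rham decomposition as $X=X'\times X''$, where $X'$ collects the irreducible factors which are not symmetric and $X''$ is symmetric. This splitting is $\Gamma$-invariant, so it defines two parallel distributions on $\bar X$.

Suppose that a lift of $e$ has a nonzero component along an irreducible factor $X_1$ of $X'$. By the Berger--Simons theorem \cite{Si}, the holonomy of $X_1$ is transitive on the unit sphere. Then (\ref{par}) gives $(\nabla_wR)(\cdot,w)w=0$ for all $w\in TX_1$. This identity classically implies $\nabla R=0$ on $X_1$, a contradiction. So $e$ is tangent to $X''$.

If $X'$ is not a point, it is not flat, and some unit vector $e'$ tangent to $X'$ has $\bar\kappa(e')>0$. The Jacobi operator of a product is a direct sum, so
$$\bar\kappa(e\cos t+e'\sin t)=\bar\kappa(e)\cos t+\bar\kappa(e')\sin t,\qquad 0\le t\le\pi/2 .$$
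For small $t>0$ this contradicts the maximality of $\bar\kappa(e)$. Hence $X$ is symmetric.

Conversely, let $X$ be symmetric. Then $\kappa$ is invariant under parallel transport, so $\bar\kappa(e)=\kappa(e)$. If $a_i$ are the eigenvalues of $S(v)$, then
$$j(v,t)=\prod_i\frac{\sinh a_it}{a_i}\le t^{n-1}e^{t\kappa(v)},$$
a factor being read as $t$ when $a_i=0$. Thus $\delta_\Gamma\le Ent(X)\le\max\kappa$, and equality holds.

Finally, both inequalities in (\ref{eqmain}) are equalities exactly when $X$ is symmetric and $\kappa$ is constant. This is the case if $X$ is flat or of rank one. On the tangent plane of a $2$-flat, $\kappa$ is a finite sum of absolute values of linear forms, which is constant on the unit circle only if it vanishes. So in higher rank, constant $\kappa$ means that $X$ is flat. Theorem \ref{main} is proved.\qed

Theorem \ref{holo} requires in addition a pointwise inequality, proved in the Appendix.

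\begin{proposition}\label{alg}
If $K\le-1$, then at each point $x$ we have $\sigma(x)\ge0$, and the mean of $\kappa$ over $U_xX$ is at least $h_0+c_n(\sqrt{1+\sigma(x)}-1)$.
\end{proposition}

Together with (\ref{eqmain}), this gives the inequality of Theorem \ref{holo}. If $\delta_\Gamma=h_0$, then $\sigma\equiv0$ and equality holds throughout (\ref{eqmain}). So $X$ is a rank one symmetric space with the holonomy and the scalar curvature of $X_0$, and is therefore isometric to $X_0$. The converse follows from Theorem \ref{main}, since $\kappa\equiv h_0$ on $X_0$.\qed

\subsection{Proof of Proposition \ref{key}}\label{proofkey}

Fix $v\in UX$ and let $M(t)=A_t(g_tv)$. By (\ref{ric}),
\begin{eqnarray*}
\frac d{dt}\log(j^2\det M)&=&\tr\,M+\tr(M^{-1}Q)\\
&=&2\kappa+\tr\big((M-S)M^{-1}(M-S)\big),
\end{eqnarray*}
all terms being evaluated at $g_tv$. For $t\ge1$, estimate (\ref{unif}) gives $\|M\|\le1+\|A\|$ and $\|M-S\|^2\ge\frac12\|A-S\|^2-t^{-2}$. The last trace is therefore at least $2\mathcal E-t^{-2}$. Integrating, we get for $t\ge1$
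\begin{equation}\label{along}
\int_0^t(\kappa+\mathcal E)(g_rv)\,dr\le\log j(v,t)+\frac{n-1}2\log\big(1+\|A(g_tv)\|\big)+C(v).
\end{equation}

Let $B=B(o,R)$ be an open ball in $X$, and let $s>\delta_\Gamma$. For $v$ based in $B$, put $T_v=\{t>0\mid\pi g_tv\in\Gamma B\}$. In polar coordinates,
\begin{eqnarray*}
\int_B\int_{U_xX}\int_{T_v}e^{-st}j(v,t)\,dt\,dv\,dx&=&\int_B\int_{\Gamma B}e^{-sd(x,y)}\,dy\,dx\\
&\le&\vol(B)^2e^{2sR}\sum_{\gamma\in\Gamma}e^{-sd(o,\gamma o)}\ <\ \infty .
\end{eqnarray*}
Since $\bar X$ has finite volume, Poincar\'e recurrence shows that $T_v$ has infinite measure for almost every $v$. So, for almost every $v$ based in $B$, there are $t_i\to\infty$ in $T_v$ with $j(v,t_i)\le e^{st_i}$. Moreover, $\|A\|$ is bounded over $\Gamma B$, being continuous and $\Gamma$-invariant. Apply (\ref{along}) at the times $t_i$, and then let $s\downarrow\delta_\Gamma$ and $R\to\infty$ along sequences. We obtain
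$$\liminf_{t\to\infty}\frac1t\int_0^t(\kappa+\mathcal E)(g_rv)\,dr\le\delta_\Gamma\qquad\mbox{for almost every }v .$$
In particular, the Birkhoff averages of the bounded function $f_N=\min(\kappa+\mathcal E,N)$ converge almost everywhere to a limit at most $\delta_\Gamma$. Hence $\int\psi f_N\,d\lambda\le\delta_\Gamma\int\psi\,d\lambda$, and we let $N\to\infty$.\qed

\section{Length spectrum rigidity}

We turn to Theorem \ref{mls}. Let $\Gamma$ act on $X$ and on the symmetric space $X_0$ with the same function $\ell$, and fix $o\in X$, $o_0\in X_0$. We reduce the problem to the following result.

\begin{theorem}[\cite{BCG}, \cite{St}; \cite{Ru} in the Cayley case]\label{storm}
Let $\bar X$, $\bar X_0$ be complete, oriented $n$-manifolds of finite volume, $n\ge3$, with $\bar X_0$ locally symmetric and negatively curved. If $f:\bar X\to\bar X_0$ is proper and of nonzero degree, then
$$Ent(X)^n\vol(\bar X)\ge|\deg f|\,Ent(X_0)^n\vol(\bar X_0).$$
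Equality holds if and only if $f$ is properly homotopic to a homothetic covering.
\end{theorem}

The reduction has two steps. In the second, Liouville measures are not normalized: they are the Riemannian volumes of the unit tangent bundles.

\begin{proposition}\label{conj}
The space $X$ is Gromov hyperbolic, and $X(\infty)$ is equivariantly homeomorphic to $X_0(\infty)$; in particular $\dim X=\dim X_0$. This homeomorphism preserves cross-ratios, and is induced by an equivariant homeomorphism $\Phi:UX\to UX_0$ which commutes with the flows and satisfies
\begin{equation}\label{rough}
|d_0(\pi\Phi v,\pi\Phi w)-d(\pi v,\pi w)|\le C\qquad\mbox{for all }v,w .
\end{equation}
\end{proposition}

\begin{proposition}\label{liou}
The Liouville measure of a Borel set $E\subset UX$ is at most that of $\Phi(E)$.
\end{proposition}

\subsection{Proof of Theorem \ref{mls}}

Apply Proposition \ref{liou} to a fundamental domain and, using (\ref{rough}), to the unit tangent bundles of large balls. We get
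\begin{equation}\label{both}
\vol(\bar X)\le\vol(\bar X_0),\qquad Ent(X)\le Ent(X_0).
\end{equation}

Let $n\ge3$. Define $F(x)\in X_0$ as the center of mass of the image under $\pi\Phi$ of the round measure on $U_xX$. Define $F':X_0\to X$ in the same way from $\Phi^{-1}$. These maps are continuous and equivariant. By (\ref{rough}) and the convexity of balls, they preserve distances up to an additive constant, and $FF'$, $F'F$ are at bounded distance from the identity. With the geodesic homotopies, they thus induce inverse proper homotopy equivalences of the quotients.

Take a subgroup $\Gamma'$ of finite index preserving both orientations. On the quotients by $\Gamma'$, the map $F$ has degree $\pm1$. By Theorem \ref{storm}, both inequalities (\ref{both}) are equalities, and there is a $\Gamma'$-equivariant isometry $X\to X_0$. Its boundary map agrees with that of Proposition \ref{conj} at the attracting fixed points of axial elements of $\Gamma'$, hence everywhere. An isometry is determined by its boundary map, so this one is $\Gamma$-equivariant.

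For $n=2$ we use Katok's conformal argument \cite{Ka}. Scale so that $X_0=\mathbb H^2$. By (\ref{rough}), the critical exponent of $\Gamma$ on $X$ is $1$. The surface $\bar X$ has finite type. Being complete of finite area, it is conformally parabolic or closed. So its metric is $\varphi^2g_1$, with $g_1$ complete, hyperbolic and of finite area. By Gauss--Bonnet and (\ref{both}), the $g_1$-mean of $\varphi^2$ is at most $1$.

If $\varphi\not\equiv1$, the mean of $\varphi$ is less than some $\theta<1$. By ergodicity, almost every $g_1$-ray then passes within a fixed distance of infinitely many $\gamma o$ with $d(o,\gamma o)\le\theta d_1(o,\gamma o)$. The Borel--Cantelli lemma, applied to their shadows, shows that the sum of $e^{-d_1(o,\gamma o)}$ over all such $\gamma$ diverges. Hence $\delta_\Gamma\ge1/\theta>1$, a contradiction. So $X$ is the hyperbolic plane, and the boundary map, which preserves cross-ratios, extends to an equivariant isometry.\qed

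\subsection{Proof of Proposition \ref{conj}}

{\bf The orbits.} We claim that $\Delta(\gamma)=d(o,\gamma o)-d_0(o_0,\gamma o_0)$ is bounded. Suppose $\Delta(\gamma_i)\to+\infty$. We may assume $\gamma_io\to\xi$ and $\gamma_i^{-1}o\to\eta$. The points joined to $\eta$ form a nonempty open set, so by \S\ref{latt}(c) it contains $\alpha\xi$ for some $\alpha\in\Gamma$. Applying (\ref{closing}) to $\alpha\gamma_i$ gives
$$d(o,\gamma_io)\le\ell(\alpha\gamma_i)+O(1)\le d_0(o_0,\gamma_io_0)+O(1),$$
a contradiction. The same argument applies with $X$ and $X_0$ exchanged.

\medskip\noindent
{\bf Hyperbolicity.} It follows that the quantity
$$d(x,y)+d(z,w)-\max\{d(x,z)+d(y,w),\ d(x,w)+d(y,z)\}$$
is bounded above for $x,y,z,w\in\Gamma o$. We extend the bound to $X$ as one does for injective hulls \cite{La}. Prolong the segment from $y$ to $x$ into a ray, and let $x'\in\Gamma o$ tend to its endpoint. Then $d(x',y)=d(x',x)+d(x,y)-o(1)$. So replacing $x$ by $x'$ decreases our quantity by at most $o(1)$. Do the same for $y$, $z$ and $w$ in turn.

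Thus $X$ is Gromov hyperbolic, and any two distinct points of $X(\infty)$ are joined by a geodesic. Since $\Delta$ is bounded and the limit sets are full, $\gamma o\mapsto\gamma o_0$ extends to an equivariant homeomorphism of the boundaries. From now on we identify them.

\medskip\noindent
{\bf The conjugacy.} This step is a variant of the argument of Otal \cite{Ot}. Put $\Psi(\xi,\eta)=2(\xi|\eta)_o-2(\xi|\eta)_{o_0}$ for $\xi\ne\eta$. For $\gamma_i$ as in \S\ref{latt}(b), formula (\ref{closing}) gives $\Delta(\gamma_i)\to\Psi(\xi,\eta)$. Comparing with $\alpha\gamma_i$, we find for $\eta\ne\xi,\alpha\xi$ that
\begin{equation}\label{coc}
\Psi(\alpha\xi,\eta)-\Psi(\xi,\eta)=b_\xi(\alpha^{-1}o,o)-b_\xi(\alpha^{-1}o_0,o_0).
\end{equation}
Orbits are dense and $\Psi$ is continuous, so $\Psi(\xi',\eta)-\Psi(\xi,\eta)$ does not depend on $\eta\neq\xi,\xi'$. This is the equality of cross-ratios. Consequently
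$$u(\xi)=\tfrac12\big(\Psi(\xi,\eta)+\Psi(\xi,\zeta)-\Psi(\eta,\zeta)\big)$$
depends only on $\xi$. It is continuous, and $\Psi(\xi,\eta)=u(\xi)+u(\eta)$.

Set $B_\xi=b_\xi(\cdot,o)+u(\xi)$ on $X$ and $B_\xi=b_\xi(\cdot,o_0)$ on $X_0$. Let $m(\xi,\eta)=-2(\xi|\eta)_{o_0}$. Then, for $z$ in either space,
\begin{equation}\label{m}
B_\xi(z)+B_\eta(z)=m(\xi,\eta)+2(\xi|\eta)_z .
\end{equation}
By (\ref{coc}), the function $B_\xi(x)-B_\xi(y)$ of $(x,y,\xi)\in X\times X_0\times X(\infty)$ is $\Gamma$-invariant.

Let $v\in U_xX$ be tangent to the geodesic from $\eta$ to $\xi$. Define $\Phi v$ as the tangent vector of the geodesic of $X_0$ from $\eta$ to $\xi$, at the point $y$ where $B_\xi(y)=B_\xi(x)$. This is an equivariant homeomorphism commuting with the flows. By (\ref{m}), also $B_\eta(y)=B_\eta(x)$, and for $\zeta\ne\xi,\eta$
$$\tfrac12\big(B_\zeta(x)-B_\zeta(y)\big)=(\xi|\zeta)_x-(\xi|\zeta)_y=(\eta|\zeta)_x-(\eta|\zeta)_y .$$
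Since $(\xi|\eta)_x=0$, hyperbolicity bounds $\min\{(\xi|\zeta)_x,(\eta|\zeta)_x\}$ by a constant. The same holds at $y$. Thus $|B_\zeta(x)-B_\zeta(y)|$ is uniformly bounded. In both spaces $d(z,z')=\sup_\zeta\big(B_\zeta(z)-B_\zeta(z')\big)$, and (\ref{rough}) follows (cp.~\cite{Bi} for CAT$(-1)$ spaces).\qed

\subsection{Proof of Proposition \ref{liou}}

Put $k=n-1$, and let $\mathbb B$ be the closed unit ball of $\mathbb R^k$, of volume $\beta$. The boundary map is not known to be differentiable. The next lemma, proved at the end of this section, makes up for that.

\begin{lemma}\label{poly}
Let $P(Y,Z)$ be a polynomial on $\mathbb R^k\times\mathbb R^k$. Let $a\mapsto Y(a)$ and $c\mapsto Z(c)$ be germs of homeomorphisms of $(\mathbb R^k,0)$ such that
$$P(Y(a),Z(c))=\langle a,c\rangle+o(|a|^2+|c|^2).$$
Then, as $\epsilon\to0$,
$$\Big|\int_{Y(\epsilon\mathbb B)}\int_{Z(\epsilon\mathbb B)}\det(\partial_Y\partial_ZP)\,dZ\,dY\Big|\sim\beta^2\epsilon^{2k}.$$
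\end{lemma}

The oriented geodesics of $X$ form a symplectic manifold, and the Liouville measure is the product of its symplectic volume $L$ with arc length. Let $L_0$ be the corresponding measure for $X_0$. Both are Radon measures on the space of pairs of distinct boundary points, and we must show $L\le L_0$. Fix a geodesic of $X$ from $\eta_0$ to $\xi_0$, with unit tangent vector $v$ at $x$.

\medskip\noindent
{\bf Small boxes in $X$.} The operator $T=A(v)+A(-v)$ on $v^\perp\cong\mathbb R^k$ is positive definite. For small $a,c\in v^\perp$, let $\xi(a)$ and $\eta(c)$ be the points near $\xi_0$ and $\eta_0$ for which $\nabla B_{\xi(a)}(x)$ and $\nabla B_{\eta(c)}(x)$ project onto $-Ta$ and $c$ in $v^\perp$. These are topological charts of $X(\infty)$.

Use $y\in v^\perp$ as a coordinate on the hypersurface $\Sigma=\exp_x(v^\perp)$. By the continuity of Hessians in \S\ref{horo}, as $(a,c,y)\to0$,
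\begin{equation}\label{grad}
\begin{array}{l}
\partial_yB_{\xi(a)}=-Ta+A(-v)y+o(|y|),\\[1mm]
\partial_yB_{\eta(c)}=c+A(v)y+o(|y|).
\end{array}
\end{equation}
A nearby geodesic has Darboux coordinates $(y,p)\in T^*\Sigma$, given by its crossing point and the restriction of its unit covector; so $L=dy\,dp$. For the geodesic from $\eta(c)$ to $\xi(a)$, the point $y$ tends to $0$ with $(a,c)$, by \S\ref{latt}(a). At that point the two expressions (\ref{grad}) add up to zero, and the second equals $p$. Hence
$$y=a-T^{-1}c+o(|a|+|c|),\qquad p=c+A(v)y+o(|a|+|c|).$$
So the local homeomorphism $(a,c)\mapsto(y,p)$ is differentiable at $0$, with Jacobian $1$. Let $E_\epsilon=\xi(\epsilon\mathbb B)\times\eta(\epsilon\mathbb B)$. In Darboux coordinates, $E_\epsilon$ lies between the images of $(1\pm o(1))\epsilon(\mathbb B\times\mathbb B)$ under the differential; the inner inclusion comes from degree theory. Therefore
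\begin{equation}\label{box}
\mathrm{diam}\,E_\epsilon=O(\epsilon),\qquad L(E_\epsilon)\sim\beta^2\epsilon^{2k}.
\end{equation}
Now integrate (\ref{grad}) from $0$ to the crossing point, and use (\ref{m}):
\begin{eqnarray*}
m(\xi(a),\eta(c))&=&B_{\xi(a)}(x)+B_{\eta(c)}(x)\\
&&-\ \tfrac12\langle T^{-1}(c-Ta),c-Ta\rangle+o(|a|^2+|c|^2).
\end{eqnarray*}
So the logarithmic cross-ratio $D(\xi,\eta)=m(\xi,\eta)-m(\xi,\eta_0)-m(\xi_0,\eta)+m(\xi_0,\eta_0)$ satisfies
\begin{equation}\label{bil}
D(\xi(a),\eta(c))=\langle a,c\rangle+o(|a|^2+|c|^2).
\end{equation}

\medskip\noindent
{\bf The same boxes in $X_0$.} For the smooth structure of $X_0(\infty)$, the Busemann functions of $X_0$ and the function $m$ are smooth. Since $m=\min(B_\xi+B_\eta)$, we have $d_\eta m=d_\eta B_\eta(z)$ for $z\in\,]\eta,\xi[$. The contact form of $UX_0$ is thus $d(B_\eta(z))-d_\eta m$, where $z$ is the footpoint. Differentiating it gives
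$$L_0=|\det(\partial_\xi\partial_\eta m)|\,d\xi\,d\eta .$$

Let $\mathfrak g$ be the Lie algebra of the isometry group of $X_0$, and let $\mathfrak n_\xi$ be the nilradical of the stabilizer of $\xi$. Choose a generator $\hat\xi$ of the line $\Lambda^k\mathfrak n_\xi\subset\Lambda^k\mathfrak g$. The Killing form induces an invariant pairing $(\cdot,\cdot)$ on $\Lambda^k\mathfrak g$, and the Cartan involution at $z$ turns it into a norm $|\cdot|_z$. By the Iwasawa decomposition, $z\mapsto|\hat\xi|_z$ is a multiple of $e^{hB_\xi(z)}$, with $h=Ent(X_0)$. For $z\in\,]\eta,\xi[$, the Cartan involution exchanges $\mathfrak n_\xi$ and $\mathfrak n_\eta$, so $|(\hat\xi,\hat\eta)|=|\hat\xi|_z|\hat\eta|_z$. Hence, near $(\xi_0,\eta_0)$,
$$e^{hD(\xi,\eta)}=\frac{(\hat\xi,\hat\eta)\,(\hat\xi_0,\hat\eta_0)}{(\hat\xi,\hat\eta_0)\,(\hat\xi_0,\hat\eta)} .$$
Use the smooth charts $\xi=\exp(Y)\xi_0$ and $\eta=\exp(Z)\eta_0$, with $Y\in\mathfrak n_{\eta_0}$ and $Z\in\mathfrak n_{\xi_0}$. Take $\hat\xi=\exp(Y)\hat\xi_0$ and $\hat\eta=\exp(Z)\hat\eta_0$. The denominator is then constant, because $\exp Y$ fixes $\hat\eta_0$ and $\exp Z$ fixes $\hat\xi_0$. The numerator is a polynomial, because $Y$ and $Z$ act nilpotently.

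So $P=(e^{hD}-1)/h$ is a polynomial in $(Y,Z)$, and by (\ref{bil}) it satisfies the hypothesis of Lemma \ref{poly}. At the origin $\partial_Y\partial_ZP=\partial_Y\partial_Zm$, which is invertible. The lemma therefore gives $L_0(E_\epsilon)\sim\beta^2\epsilon^{2k}$.

Thus $L_0(E_\epsilon)/L(E_\epsilon)\to1$ at every geodesic. By (\ref{box}), $E_\epsilon$ fills a definite proportion of a coordinate ball centered at that geodesic, so Lebesgue's differentiation theorem applies. The part of $L_0$ which is absolutely continuous with respect to $L$ has density $1$, and $L\le L_0$.\qed

\noindent{\bf Proof of Lemma \ref{poly}.}
Let $N=\deg P$, $\mathcal Y=Y(\epsilon\mathbb B)$ and $\mathcal Z=Z(\epsilon\mathbb B)$. With $(e_i)$ the standard basis, put
$$\phi_i=\epsilon^{-2}P(\cdot,Z(\epsilon e_i)),\qquad\psi_i=\epsilon^{-2}P(Y(\epsilon e_i),\cdot),\qquad1\le i\le k .$$
As $\epsilon\to0$, we have $\phi_i(Y(\epsilon a))\to a_i$ and $\psi_i(Z(\epsilon c))\to c_i$, uniformly on $\mathbb B$. So the polynomial $r=\epsilon^{-2}P-\sum_{i\le k}\phi_i\psi_i$ satisfies $|r|\le\theta^2$ on $\mathcal Y\times\mathcal Z$, for some positive $\theta=\theta(\epsilon)\to0$.

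Let $l$ be the dimension of the space of polynomials of degree at most $N$ on $\mathbb R^k$. The compact set $\mathcal Y$ has nonempty interior. Choose $Y_1,\dots,Y_l\in\mathcal Y$ maximizing the absolute value of the interpolation determinant; the maximum is positive. By Cramer's rule, the associated Lagrange polynomials $q_i$ satisfy $|q_i|\le1$ on $\mathcal Y$. Put $\phi_{k+i}=\theta q_i$ and $\psi_{k+i}=\theta^{-1}r(Y_i,\cdot)$. These are bounded by $\theta$ on $\mathcal Y$ and $\mathcal Z$ respectively, and $\epsilon^{-2}P=\sum_{i\le k+l}\phi_i\psi_i$. By the Cauchy--Binet formula,
$$\epsilon^{-2k}\int_{\mathcal Y}\int_{\mathcal Z}\det(\partial_Y\partial_ZP)=\sum_{|I|=k}\int_{\mathcal Y}\det(d\phi_I)\int_{\mathcal Z}\det(d\psi_I),$$
where $\phi_I=(\phi_i)_{i\in I}:\mathbb R^k\to\mathbb R^k$, and likewise for $\psi_I$.

By the area formula, $\int_{\mathcal Y}\det(d\phi_I)$ is the integral, over regular values $z$, of the signed number of preimages of $z$ in $\mathcal Y$. By B\'ezout's theorem there are at most $N^k$ preimages, whatever $\epsilon$ is. If $I\ne\{1,\dots,k\}$, the set $\phi_I(\mathcal Y)$ has volume $O(\theta)$, so the integral tends to $0$.

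If $I=\{1,\dots,k\}$, the map $a\mapsto\phi_I(Y(\epsilon a))$ is uniformly close to the identity of $\mathbb B$. By degree theory, the signed number is $0$ for $|z|>1+o(1)$, and equals the local degree $\pm1$ of $Y$ for $|z|<1-o(1)$. So the integral tends to $\pm\beta$. The same argument applies to $\psi_I$.\qed

\section{Appendix: curvature and special holonomy}

We prove Proposition \ref{alg}. The function $\omega(s)=\sqrt{1+s}-1$ is increasing and concave on $[0,\infty)$ and vanishes at $0$. So it is subadditive, and $\omega(cs)\ge\min(c,1)\,\omega(s)$ for $c>0$. All eigenvalues of $Q(v)$ are at least $1$.

\medskip\noindent
{\bf Case 1: $SO(n)$.} Here $\sigma\geq0$ is the sum of the numbers $q-1$, where $q$ runs over the eigenvalues of $Q(e_1),\dots,Q(e_n)$ for an orthonormal basis $(e_i)$. By subadditivity, $\sum_i\kappa(e_i)\ge n(n-1)+\omega(\sigma)$. Averaging over bases gives the claim, with constant $1/n$.

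\medskip\noindent
{\bf Case 2: $U(n/2)$.} Let $\mathcal R$ be the symmetric form on bivectors whose quadratic form is $\mathcal R(u\wedge w)=-\langle R(u,w)w,u\rangle$. Put $H(u)=\mathcal R(u\wedge Ju)$. The K\"ahler and Bianchi identities show that $Ju\wedge w+u\wedge Jw$ lies in the kernel of $\mathcal R$, and that
\begin{equation}\label{bis}
\mathcal R(u\wedge Ju,w\wedge Jw)=\mathcal R(u\wedge w)+\mathcal R(u\wedge Jw).
\end{equation}
Expanding, we obtain an identity of the kind used by Berger \cite{Ber}:
\begin{equation}\label{berger}
\begin{split}
\mathcal R\big((u+sw)\wedge J(u-sw)\big)={}&H(u)+s^4H(w)\\
&-2s^2\big(\mathcal R(u\wedge w)+\mathcal R(u\wedge Jw)\big).
\end{split}
\end{equation}
Let $u,w$ be unit vectors spanning orthogonal complex lines. Since $K\le-1$, the left side is at least $(1+s^2)^2$, and the last bracket is at least $2$. So $(H(u)-1)+s^4(H(w)-1)\ge6s^2$ for all $s$. This yields $(H(u)-1)(H(w)-1)\ge9$, and therefore
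$$f(u,w):=H(u)+H(w)-8\ge0,\qquad H(u)H(w)\ge16 .$$
The largest eigenvalue of $Q(u)$ is at least $H(u)$, so $\kappa(u)\ge n-2+\sqrt{H(u)}$. Thus
$$\kappa(u)+\kappa(w)\ge2n-4+\sqrt{16+f}=2n+4\,\omega(f/16).$$
The mean of $H$ on the unit sphere is $-4\,\scal/(n(n+2))$, and $\scal_{X_0}=-n(n+2)$. So the mean of $f$ over all pairs $(u,w)$ is $\bar f=8\sigma/(n(n+2))$; in particular $\sigma\ge0$. The nonnegative function $f$ lies in a fixed finite dimensional space of polynomials, so $f\le C\bar f$ for some $C=C(n)\ge1$. By concavity, the mean of $\omega(f)$ is at least $\omega(C\bar f)/C\ge\omega(\bar f)/C$. Averaging the last display gives the claim.

\medskip\noindent
{\bf Case 3: $Sp(n/4)Sp(1)$.} By Alekseevskii's decomposition (see \cite{Sa}), $R=(1+t)R_0+W$ for some $t\in\mathbb R$. Here $R_0$ is the curvature tensor of $X_0$, and $W$ is a Ricci flat curvature tensor whose values commute with the quaternionic structure. Thus $\sigma=n(n+8)t$. Moreover, $W$ is $Sp(1)$-invariant and satisfies the K\"ahler identities for every unit imaginary quaternion $I$. Define $\mathcal W$ from $W$ as above, and put $H_I(u)=\mathcal W(u\wedge Iu)$.

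Let $I,J,K$ be a standard triple. Invariance under $J$ shows that $Ju\wedge Ku+u\wedge Iu$ lies in the kernel of $\mathcal W$. So (\ref{bis}), applied to $\mathcal W$, $I$ and $w=Ju$, gives
\begin{equation}\label{sum}
H_I(u)+H_J(u)+H_K(u)=0 .
\end{equation}
If $u,w$ span orthogonal quaternionic lines, their plane has $R_0$-curvature $-1$, so $\mathcal W(u\wedge w)\ge-t|u|^2|w|^2$. For unit vectors $u,w$ of this kind, the same bound applies to the pairs $(u,Iw)$ and $(u+w,I(u-w))$. Hence (\ref{berger}) with $s=1$ gives $H_I(u)+H_I(w)\ge-8t$.

For a unit quaternion $q$ we have $H_I(qw)=H_{q^{-1}Iq}(w)$. By (\ref{sum}), we may therefore choose $w$ in its quaternionic line so that $H_I(w)\le0$. It follows that $H_I(u)\ge-8t$ for all $I$ and all unit $u$. Using (\ref{sum}) again, $t\ge0$.

Consider the quadratic form of $Q(u)$ restricted to the span of $Iu,Ju,Ku$. Its trace is $12+12t$, and its eigenvalues are at least $a=\max(1,4-4t)$. By the min-max principle, the three largest eigenvalues of $Q(u)$ dominate these three. By concavity of the square root,
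$$\kappa(u)\ge n-4+\chi(t),\qquad\chi(t)=2\sqrt a+\sqrt{12+12t-2a}.$$
On $[0,\frac34]$ the function $\chi$ is concave, with $\chi(0)=6$ and $\chi(\frac34)=2+\sqrt{19}>6$. For $t\ge\frac34$ it equals $2+\sqrt{10+12t}$. So $\chi(t)\ge6+c\,\omega(t)$ for an absolute constant $c>0$, which gives the claim.

\medskip\noindent
{\bf Case 4: $Spin(9)$.} Here $X$ is symmetric \cite[Ch.~10]{Bes}, so $R=(1+t)R_0$ with $t\ge0$. Then $\kappa=22\sqrt{1+t}$ and $\sigma=576\,t$.\qed

\end{document}
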